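\documentclass[12pt,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\sC}{{}^*\C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bH}{\mathbf H}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\st}{st}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
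\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}

\title{Exponential Algebraic Closedness for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Exponential Algebraic Closedness conjecture predicts that every free and rotund variety meets the graph of the exponential map of a complex semiabelian variety.

We prove the conjecture for all abelian varieties, and show that the intersection is Zariski dense. There is no restriction on the dimension, the endomorphisms or the periods. The equations are solved in blocks, at a succession of scales. At each scale, a new degeneration theorem for varieties over valued fields reduces the problem to a linear one.
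\end{abstract}

\noindent{\small\textbf{\textit{Keywords.}} Exponential Algebraic Closedness, abelian varieties, Zilber's conjecture.}

\noindent{\small\textbf{\textit{2020 MSC.}} Primary: 14K20, 11G10; Secondary: 03C60, 03H05, 12J10.}

\tableofcontents

\section{Introduction}

Zilber \cite{Zil05} conjectured that a system of equations in polynomials and the exponential function has a complex solution unless there is a geometric obstruction. Bays and Kirby \cite{BK18} extended the question to other exponential maps, including the Weierstrass $\wp$-functions.

Let $A$ be a complex semiabelian variety with Lie algebra $\fa$ and exponential map $\exp:\fa\to A$. Let $V\subseteq\fa\times A$ be an irreducible algebraic subvariety. For a connected algebraic subgroup $B$ with Lie algebra $\fb$, write $V/B$ for the Zariski closure of the image of $V$ in $\fa/\fb\times A/B$. Then $V$ is
\begin{itemize}
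\item \emph{rotund} if $\dim V/B\geq\dim A/B$ for every $B$;
\item \emph{free} if for every $B\neq A$, neither $V\to\fa/\fb$ nor $V\to A/B$ is constant.
\end{itemize}
An \emph{exponential point} is a point of the form $(z,\exp z)$.

\begin{conjecture}[EAC; see {\cite[Conjecture 1.3]{AKM23}}]\label{conj}
Every free and rotund variety contains an exponential point.
\end{conjecture}

For abelian varieties, Aslanyan, Kirby and Mantova \cite{AKM23} proved the conjecture when $V$ projects dominantly to $\fa$. Gallinaro \cite{Gal24} proved it when $V$ is the product of a linear subspace of $\fa$ and a subvariety of $A$. For $\gm^n$ the corresponding cases are due to Brownawell and Masser \cite{BM17} and to Gallinaro \cite{Gal23}, and Mantova and Masser \cite{MM24} treated varieties whose projection to $\fa$ is a curve. Each of these results restricts the shape of that projection.

In this paper we prove the abelian case in full.

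\begin{theorem}\label{main}
Let $A$ be a complex abelian variety and let $V\subseteq\fa\times A$ be a free and rotund subvariety. Then the exponential points of $V$ are Zariski dense in $V$.
\end{theorem}

Taking for $A$ a product of elliptic curves, we obtain the analogue of Zilber's Nullstellensatz for any finite collection of $\wp$-functions, with or without complex multiplication. The theorem also verifies the hypothesis of \cite[Theorem 1.9]{BK18}, so it implies that $(\C,+,\times,\exp_A)$ is quasiminimal for every simple abelian variety $A$. Conjecture~\ref{conj} for $\gm^n$ remains open (see \cite{Asl26}), and we do not prove it here.

To explain the method, we recall the idea of \cite{AKM23}. If $V$ projects dominantly to $\fa$, then on $V$ the coordinate $w\in A$ is an algebraic function of $z\in\fa$. It is almost constant on large balls near infinity, so there is a solution for each lattice point in such a ball. Three difficulties arise in general.

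The first is that different quotients of $z$ grow at different rates, and a limit of $V$ at infinity need not be rotund. We prove that the rates and the limit can always be chosen so as to preserve a given supermodular system of dimension inequalities (Theorem~\ref{degeneration}).

The second is that the solutions of some of the equations may force the other coordinates very close to a special subvariety. For instance, when the periods form a ring, a polynomial can send periods to periods. So the limit cannot be chosen once and for all. We solve one block of equations at a time, and choose the degeneration for a block only when we reach it.

The third is that we must keep the solutions generic. In \cite{AKM23} the solutions are the values of an analytic map at lattice points. We construct a weak form of such a parametrisation and carry it through the argument, so that genericity follows from Ax's theorem.

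\paragraph{Overview of the paper}
Section~\ref{sec:example} illustrates the method. The next three sections provide the tools: the linear problem in Section~\ref{sec:linear}, the degeneration theorem in Section~\ref{sec:degen}, and a nonstandard language for asymptotics in Section~\ref{sec:slow}. We prove Theorem~\ref{main} in Section~\ref{sec:proof}, and discuss the limits of the method in Section~\ref{sec:final}.

\paragraph{Conventions}
Lie algebras are denoted by the corresponding Fraktur letters. For abelian subvarieties, $B\cap B'$ means the identity component of the intersection. If an abelian variety is defined over an algebraically closed field, then so are its abelian subvarieties, and there are countably many of them. A function $c$ is \emph{supermodular} if
\[c(B+B')+c(B\cap B')\geq c(B)+c(B'),\]
and \emph{submodular} if $-c$ is supermodular. The dimension of the image of an irreducible variety modulo a subgroup is a submodular function of the subgroup. The maximisers of a supermodular function are closed under sum and intersection. Maximising a supermodular function over some of its arguments gives a supermodular function of the others.

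\section{An example}\label{sec:example}

Let $\wp$ have period lattice $\Lambda=\Z[i]$, let $\mathcal E$ be the corresponding elliptic curve, and let $\xi$ be the function on $\mathcal E$ with $\xi\circ\exp=\wp$. Consider the equation
\begin{equation}\label{eq:example}
\wp(\wp(z))=z\,\wp(z^2).
\end{equation}
Its solutions give exponential points of the threefold $V\subseteq\C^3\times\mathcal E^3$ defined by
\[z_2=z_1^2,\qquad z_3=\xi(w_1),\qquad \xi(w_3)=z_1\xi(w_2).\]
This variety is free and rotund, and its projection to $\C^3$ is a nonlinear surface.

We solve the three equations $w_j=\exp z_j$ in turn. First we decide that $z_3=u$ will be large and lie in a fixed sector. This puts $w_1$ near the origin of $\mathcal E$. The first equation is then solved by $z_1=\lambda+x(u)$, where $\lambda\in\Lambda\setminus\{0\}$ and $x(u)\to0$ is a branch of $\wp^{-1}(u)$.

Now $z_2$ hardly varies with $u$, so we use the second equation to define $w_2$. Since $\lambda^2\in\Lambda$, we get $w_2=\exp(2\lambda x+x^2)$. This tends to the origin as $u\to\infty$, whichever $\lambda$ we chose, although the algebraic equations gave no reason for $w_2$ to be special. Only at this point do we learn the limit of $w_3$.

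Finally, $w_3=\exp y(u)$ for a holomorphic function $y(u)\to0$. The third equation reads $u-y(u)\in\Lambda$, and it has a solution near every large lattice point of a smaller sector. These are solutions of \eqref{eq:example}.

The proof of Theorem~\ref{main} uses the same two operations. Either we solve a block of equations, while sending a later block of variables to infinity, or we use a block of equations to define new functions.

\section{Linear subspaces}\label{sec:linear}

We use Ax's theorem in the following form; see \cite{Ax72} and \cite[Theorem 3.8]{Kir09}.

\begin{fact}[Ax]\label{ax}
Let $G$ be an abelian variety over an algebraically closed subfield of a field $C$ of characteristic $0$, and let $u$ be a tuple of variables. Suppose that $x\in\fg(C[[u]])$ and $y\in G(C[[u]])$ satisfy $d\log y=dx$. Let $H$ be the smallest abelian subvariety such that $x$ is constant modulo $\fh$. If $F$ is a subfield of $\operatorname{Frac}C[[u]]$ containing $C(x,y)$, and the gradients of its elements span a space of dimension $r$, then
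\[\td(F/C)\geq\dim H+r.\]
\end{fact}

This is usually stated for $F=C(x,y)$. The general case follows because an element whose gradient is independent of those of a field is transcendental over that field.

For the rest of the section, $G$ is a complex abelian variety, $Y\subseteq G$ is an irreducible subvariety, and $L\subseteq\fg$ is a complex linear subspace. We regard tangent spaces of $Y$ as subspaces of $\fg$. Ax's theorem yields transversality, as in \cite{Kir19}.

\begin{lemma}\label{tangent}
Let $y\in Y$ be generic over an algebraically closed field of definition of $G$, $Y$ and $L$, and put $U=T_yY$. Let $H$ be the smallest abelian subvariety with $L\cap U\subseteq\fh$. Then $(L\cap\fh)+(U\cap\fh)=\fh$.
\end{lemma}

\begin{proof}
Let $y=\exp x$. By genericity, near $x$ the set $\exp^{-1}(Y)\cap(x+L)$ is a manifold of dimension $\dim(L\cap U)$ whose tangent spaces lie in $\fh$. So it lies in $x+(L\cap\fh)$. Its exponential lies in $Y\cap(y+H)$, which has dimension at most $\dim(U\cap\fh)$ at $y$. Fact~\ref{ax} gives $\dim(L\cap\fh)+\dim(U\cap\fh)\geq\dim\fh+\dim(L\cap U)$.
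\end{proof}

The next result is a variant of Gallinaro's theorem \cite{Gal24}, and like that theorem it rests on the positivity of an intersection number. We need the solutions to be generic in $Y$ even when $Y$ lies in a proper coset, so we give a proof.

\begin{proposition}\label{linear}
Suppose that $L$ is not contained in the Lie algebra of a proper abelian subvariety, and that $L+T_yY=\fg$ for some smooth point $y$ of $Y$. Let $\T$ be the closure of $\exp L$ in the complex topology, and let $\tau\in G$. Then $Y\cap(\tau+\T)$ is not contained in a countable union of proper subvarieties of $Y$.
\end{proposition}

\begin{proof}
We may take $\tau=0$. The real torus $\T$ is Zariski dense in $G$, so a proper subvariety of $G$ meets it in a null set. This settles the case $Y=G$. Otherwise we replace $L$ by a very general subspace of dimension $\dim G-\dim Y$, which preserves the hypotheses. It then suffices to prove the following.
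\begin{enumerate}
\item The set $(Y\cap\T)+\exp L$ has positive measure in $\T$.
\item If $Y'\subsetneq Y$ is a subvariety, then $(Y'\cap\T)+\exp L$ is null in $\T$.
\end{enumerate}

For (1), let $\omega$ be the invariant form on $G$ given by a positive volume form of $\fg/L$. It is nonnegative on $Y$, and $\int_Y\omega>0$. If $\chi$ is a nontrivial character of $G/\T$, then $\chi\omega$ is closed. It is a multiple of its own Lie derivative along a suitable invariant vector field, so it is exact. Hence
\[\int_Y\phi\,\omega=\int_Y\omega\cdot\int_{G/\T}\phi\]
for all continuous $\phi$ on $G/\T$, with Haar measure normalised.

Let $L_0$ be the closed unit ball of $L$, and let $\Sigma$ be the image of the map $Y\times L_0\to G$ given by $(y,l)\mapsto y+\exp l$. This map is subanalytic with compact domain, so almost all its fibres are finite of bounded size. The area formula now gives $\kappa>0$ with $\int_\Sigma\phi\geq\kappa\int_{G/\T}\phi$ for all continuous $\phi\geq0$. So $\Sigma$ has measure at least $\kappa$ in almost every coset of $\T$. As $\Sigma$ is compact, this measure is an upper semicontinuous function of the coset, and the bound holds for every coset. Since $\Sigma\cap\T=(Y\cap\T)+\exp L_0$, we have (1).

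For (2), let $\ft$ be the Lie algebra of $\T$ and put $\ft_\C=\ft+i\ft$. A complex submanifold of $\ft_\C/L$ of positive codimension meets $\ft/L$ in a null set. So if (2) fails, then $\exp^{-1}(Y')\cap\ft_\C$ contains a connected complex manifold $\mathcal U$ which maps biholomorphically onto an open subset of $\ft_\C/L$.

Let $H$ be minimal such that $\mathcal U$ lies in a coset of $\fh$. Then $\ft_\C\subseteq L+\fh$. So the image of $\T$ in $G/H$ is a complex subtorus, and by Zariski density it is $G/H$. Thus $\ft_\C+\fh=\fg$. Fact~\ref{ax} gives
\[\dim Y'+(\dim\ft_\C+\dim H-\dim G)\geq\dim H+(\dim\ft_\C-\dim L).\]
This says that $\dim Y'\geq\dim Y$, a contradiction.
\end{proof}

\section{Degenerations}\label{sec:degen}

In this section $F$ is an algebraically closed field with a nontrivial valuation $|\cdot|$ of any rank, trivial on an algebraically closed subfield $k_0$ of characteristic $0$. The residue field is $\bar F$. We write the value group $\Gamma$ multiplicatively and identify it with a subgroup of $F^\times$ by choosing a section. Let $G$ be an abelian variety over $k_0$.

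\subsection{Initial varieties}

Let $Z\subseteq\A^n\times G$ be a closed subvariety over $F$ of pure dimension, and let $a\in\Gamma^n$. We write $Z_a$ for the set of residues of the points $(x_1/a_1,\dots,x_n/a_n,y)$, where $(x,y)\in Z(F)$ and $|x_i|\leq a_i$ for all $i$. For a variety $X$ over $\bar F$, we define $X_a$ by extending scalars to the Hahn field $\bar F((\Gamma))$.

A finite set of \emph{hyperplanes} $a^u=\gamma$, with $u\in\Z^n$ and $\gamma\in\Gamma$, divides $\Gamma^n$ into \emph{cells}. The \emph{closure} of a cell is obtained by making its strict inequalities weak. The next lemma is a standard property of Chow polytopes and Gr\"obner complexes \cite{KSZ92,MS15}.

\begin{lemma}\label{initial}
The set $Z_a$ is empty or Zariski closed of pure dimension $\dim Z$, and its formation commutes with extension of the valued field. There is a finite set of hyperplanes such that, for all $g\in\mathrm{GL}_n(k_0)$ and all $a$ in the closure of the cell of $a'$,
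\[(gZ)_{a'}=\bigl((gZ)_a\bigr)_{a'/a}.\]
\end{lemma}

\begin{proof}
Take the Chow form of the closure of $Z$ in a Segre embedding of $\mathbb P^n\times G$. Scaling by $a$ multiplies each coefficient by a monomial in $a$. Keeping the residues of the largest scaled coefficients gives the Chow form of the specialised cycle, and $Z_a$ is the affine part of its support. This proves the first assertion.

Applying $g$ replaces the coefficients by $k_0$-linear combinations of them. These have only finitely many absolute values, since elements with distinct nonzero absolute values are $k_0$-linearly independent. So finitely many hyperplanes decide, for all $g$, which scaled coefficients are largest. If $a$ is in the closure of the cell of $a'$, then the coefficients which are largest at $a'$ are those, among the largest at $a$, whose monomial is largest at $a'/a$.
\end{proof}

For $X$ over $\bar F$ and $q\in\Q^n$, the same description shows that $X_{\gamma^q}$ is independent of $\gamma>1$, and is invariant under the one-parameter group with weights $q$.

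\subsection{The degeneration theorem}

Let $E$ be a finite-dimensional $k_0$-vector space. Let $\mathcal L$ be a set of subspaces which contains $0$ and $E$ and is closed under sum and intersection. Let $c:\mathcal L\to\Z$ be supermodular and order-reversing, with $c(E)=0$. Let $c_1$ be a supermodular integer-valued function on the abelian subvarieties of $G$, with $c_1(G)=0$.

A \emph{weighting} is given by a basis $(v_i)$ of $E$ and weights $a_i\in\Gamma$ such that all the spaces $E_{\geq\gamma}=\langle v_i:a_i\geq\gamma\rangle$ belong to $\mathcal L$. We identify weightings which define the same filtration, and put $\gr E=\bigoplus_\gamma E_{\geq\gamma}/E_{>\gamma}$. For $Z\subseteq E\times G$, the variety $Z_a\subseteq\gr E\times G$ depends only on the filtration.

A \emph{graded subgroup} of $\gr E\times G$ is a subgroup
\[N=\Bigl(\bigoplus_\gamma N_\gamma/E_{>\gamma}\Bigr)\times H,\]
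where $N_\gamma\in\mathcal L$ lies between $E_{>\gamma}$ and $E_{\geq\gamma}$, and $H$ is an abelian subvariety. We put
\[c(N)=c_1(H)+\sum_\gamma\bigl(c(N_\gamma)-c(E_{\geq\gamma})\bigr).\]
We write $\pi_NX$ for the Zariski closure of the image of $X$ modulo $N$.

\begin{theorem}\label{degeneration}
Let $Z\subseteq E\times G$ be an irreducible variety over $F$ such that
\begin{equation}\label{eq:demand}
\dim\pi_{E'\times H}Z\geq c(E')+c_1(H)
\end{equation}
for all $E'\in\mathcal L$ and all abelian subvarieties $H$. Let $\gamma_0\in\Gamma$. Then there are a weighting $a$ with all weights at least $\gamma_0$, and an irreducible component $X$ of $Z_a$, such that $\dim\pi_NX\geq c(N)$ for every graded subgroup $N$.
\end{theorem}

The proof is in the spirit of Langton's semistable reduction \cite{Lan75}: we modify a bad degeneration along the subgroup where the inequalities fail most. It takes up the rest of the section, and is by induction on $\dim E+\dim G$.

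\subsection{Frames}

We need room for auxiliary functions. So let $Z\subseteq E\times G\times\A^l$ be irreducible and satisfy \eqref{eq:demand}, where all projections retain the factor $\A^l$.

A \emph{frame} $\ff=(a,X)$ consists of a weighting of $E$ with weights at least $\gamma_0$, arbitrary weights on the coordinates of $\A^l$, and an irreducible closed subvariety $X\subseteq Z_a$. Frames exist, since $Z_a\neq\emptyset$ when the weights are large. The function
\[\delta_X(N)=c(N)-\dim\pi_NX\]
is supermodular and bounded above. Let $\delta(\ff)$ be its maximum and let $N(\ff)$ be its largest maximiser. We have to find a frame with $\delta(\ff)\leq0$.

Call a weight $\gamma$ \emph{active} if $N(\ff)_\gamma\neq E_{\geq\gamma}$. Put $E^*(\ff)=N(\ff)_\gamma$ for the largest active weight $\gamma$, and $E^*(\ff)=E$ if there is none. Let $H(\ff)$ be the abelian part of $N(\ff)$. Since $c$ is order-reversing,
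\begin{equation}\label{eq:star}
c(N(\ff))\leq c(E^*(\ff))+c_1(H(\ff)).
\end{equation}

We say that $\ff'=(a',X')$ \emph{refines} $\ff=(a,X)$ if, in a common basis of $E$, we have $a'_i<a'_j$ whenever $a_i<a_j$, and $X'\subseteq X_{a'/a}$. A graded subgroup $N$ for $a$ then has an associated graded subgroup $\gr N$ for $a'$, of the same dimension. Supermodularity gives $c(N)\leq c(\gr N)$. Also $\pi_{\gr N}X'$ lies in an initial variety of $\pi_NX$. Therefore
\begin{equation}\label{eq:semi}
\delta_X(N)\leq\delta_{X'}(\gr N).
\end{equation}

We allow two kinds of \emph{move} between frames. Neither changes the weights on $\A^l$.

A \emph{coarsening} passes from $\ff'$ to a frame $\ff$ which it refines, where $a_i=a'_i$ whenever $a'_i$ is active for $\ff'$. By \eqref{eq:semi}, the pair $(\delta(\cdot),\dim N(\cdot))$ does not increase lexicographically. If this pair is unchanged, then $\gr N(\ff)=N(\ff')$. In that case the active weights and $H(\cdot)$ are unchanged, and $E^*(\ff)\supseteq E^*(\ff')$. Enlarging $X$ is an example of a coarsening.

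An \emph{expansion} along a maximiser $N$ of $\delta_X$ passes from $\ff$ to a refinement $\ff'$ such that:
\begin{itemize}
\item $a'_i\geq a_i$ for all $i$, and the $v_i$ with $a'_i>a_i$ span the vector part of $N$;
\item $\pi_NX'=\pi_NX$, where we identify $N$ with $\gr N$;
\item $\delta_{X'}(N')\leq\delta(\ff)$ for all graded subgroups $N'\subseteq N$.
\end{itemize}
The two frames have the same graded subgroups containing $N$, and $\delta_X=\delta_{X'}$ on these. For any $N'$ we have $\delta_{X'}(N')\leq\delta_{X'}(N'+N)+\delta_{X'}(N'\cap N)-\delta_{X'}(N)\leq\delta(\ff)$. So an expansion preserves $\delta(\cdot)$, $N(\cdot)$, the active weights and $E^*(\cdot)$.

Theorem~\ref{degeneration} follows by repeated use of the next claim with $l=0$.

\begin{claim*}
If $\delta(\ff)>0$, then finitely many moves lead from $\ff$ to a frame with smaller $\delta$.
\end{claim*}

\begin{proof}
We use induction on $\dim N(\ff)$, for all $l$ and $Z$ at once. Put $\delta=\delta(\ff)$ and suppose that the claim fails for $\ff$. By induction, all frames reachable from $\ff$ have the same $\delta$ and the same $\dim N(\cdot)$. So they have the same active weights and the same $H=H(\ff)$. Replacing $\ff=(a,X)$ by a reachable frame, we may assume that they also have the same $E^*=E^*(\ff)$, and that $X$ is a component of $Z_a$. The closure of the image of $X$ in $G/H$ can only grow under these moves. Fix an affine open $U\subseteq G/H$ over $k_0$ which meets it.

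\emph{An auxiliary function.} There is a valuation on $F(Z)$, extending that of $F$, whose centre is the generic point of $X$. Its residual transcendence degree is $\dim Z$. By Abhyankar's inequality its value group is $\Gamma$, and every intermediate field has residual transcendence degree equal to its transcendence degree. The residue field of $F(\pi_{E^*\times H}Z)$ contains the function field of $\pi_{N(\ff)}X$, and by \eqref{eq:demand} and \eqref{eq:star} it is transcendental over it. Hence there is a regular function $\phi$ on $E/E^*\times U\times\A^l$, defined over $F$, such that the residue of $\phi/|\phi|$ is transcendental over the function field of $\pi_{N(\ff)}X$.

Let $Z^+\subseteq E\times G\times\A^{l+1}$ be the closure of the graph of $\phi$ on $Z$. Forgetting the last coordinate sends a frame of $Z^+$ to a frame of $Z$, its \emph{projection}. Call a frame $(a^+,X^+)$ of $Z^+$ \emph{useful} if its projection $\ff_1$ is reachable from $\ff$ and $\delta_{X^+}(N(\ff_1))<\delta$. We have just shown that useful frames exist. Write $b$ for the weight of the last coordinate.

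\emph{Maximising $b$.} In a useful frame the last coordinate is not constant on $X^+$. So $b=|\phi|$ at some point of $Z$ whose image in $G/H$ reduces into $U$, whose coordinates in $\A^l$ are bounded by their fixed weights, and whose image in $E/E^*$ is bounded by the largest active weight. Thus $b$ is bounded above.

Take the hyperplanes of Lemma~\ref{initial} for $Z^+$. Add the hyperplanes $a_i=a_j$, $a_i=\gamma_0$, and $a_i=\gamma$ for each active weight $\gamma$. If a useful frame has its weights in a cell, then each point of the closure of that cell is the weight vector of a frame which it refines. On projections this is a coarsening, and by \eqref{eq:semi} the new frame is useful. So the weight vectors of useful frames form a finite union of closed cells. By Fourier--Motzkin elimination, some useful frame $\ff^+$ has maximal $b$.

\emph{We may assume that $\delta(\ff^+)=\delta-1$.} Otherwise $\delta(\ff^+)=\delta$. Then every maximiser for $\ff^+$ is a maximiser for its projection, and usefulness gives $\dim N(\ff^+)<\dim N(\ff)$. By induction, there is a sequence of moves from $\ff^+$ along which $\delta$ drops at the last move.

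We check successively that these project to moves of frames of $Z$. Before each move, the frame and its projection both have maximum $\delta$, so maximisers of the frame are maximisers of the projection. Hence a coarsening projects to a coarsening. In an expansion along $N$, the last coordinate is algebraic over the other coordinates modulo $N$. So forgetting it does not change $\delta_{X'}(N')$ for $N'\subseteq N$, and an expansion projects to an expansion. The last frame is therefore useful, has the same $b$, and has maximum $\delta-1$.

\emph{Increasing $b$.} Write $\ff^+=(a^+,X^+)$, let $\ff_1=(a,X)$ now denote its projection, and put $N=N(\ff_1)$. Then $N$ maximises $\delta_{X^+}$, and $N\neq\gr E\times G$ because $\delta>0$. Let $(\xi,t)$ be a generic point of $\pi_NX^+$, where $t$ is the last coordinate. It is transcendental over $F'_0=\bar F(\xi)^\alg$. Give $F'=F'_0(t)^\alg$ a valuation which is trivial on $F'_0$ and has $|t|>1$. Lift $\xi$ to an $F'_0$-point $\tilde\xi$.

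A component of the fibre of $X^+$ over $(\xi,t)$, translated by $-\tilde\xi$, is a variety $Z'\subseteq N$ over $F'$. As $N$ is a maximiser, we have $\dim\pi_{N'}Z'\geq c(N')-c(N)$ for all graded $N'\subseteq N$. Apply Theorem~\ref{degeneration} to $Z'$, with these lower bounds and the lattice of graded subspaces. We obtain weights $t^{q_i}$ on the vector part of $N$, with $q_i\geq1$ rational, and a component of the initial variety with generic point $p$ over $F'_0$.

Choose the basis for these weights to be homogeneous, extend it to a homogeneous basis of $\gr E$, and lift it to $E$. Put $q_i=0$ on the added basis vectors and on $\A^l$, and $q_i=1$ on the last coordinate. We may take $\tilde\xi$ to have zero coordinates along the vector part of $N$, as these do not affect the initial variety. Then $(\tilde\xi+p,1)$ lies on $(X^+)_{t^q}$. Let $X^\dagger$ be the $\bar F$-Zariski closure of its orbit under the one-parameter group with weights $q$.

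For $\gamma>1$ in $\Gamma$ close enough to $1$, Lemma~\ref{initial} shows that $(a^+\gamma^q,X^\dagger)$ is a frame refining $\ff^+$. Let $X'$ be the projection of $X^\dagger$. Then $\pi_NX'=\pi_NX$, and for all graded $N'\subseteq N$ we have
\[\dim\pi_{N'}X'\geq\dim\pi_NX+c(N')-c(N)=c(N')-\delta.\]
So the projected frame is an expansion of $\ff_1$. Moreover $\dim\pi_NX^\dagger=\dim\pi_NX+1$. Thus we have a useful frame with last weight $b\gamma>b$, a contradiction.
\end{proof}

\section{Slow functions}\label{sec:slow}

We will meet many scales at once, and it is convenient to treat them as elements of a nonprincipal ultrapower $\sC$ over $\mathbb N$. We write $x\approx y$ if $x-y$ is infinitesimal, $x\ll y$ if $x/y\approx0$, and $\st$ for the standard part. The finite elements form a valuation ring with residue field $\C$.

Fix an infinite $R>0$. A number $x$ is \emph{moderate} if $|x|<R^j$ for some $j\in\mathbb N$, and \emph{negligible} if $|x|<R^{-j}$ for all $j\in\mathbb N$. The moderate numbers modulo the negligible ones form a field $\K$, introduced by Robinson \cite{Rob73}.

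A function on an internal polydisc $D$ is \emph{tame} if it is holomorphic and definable with parameters in the ultrapower of the o-minimal structure $\R_{\mathrm{an}}$ \cite{DD88}. A tame function $f$ is \emph{slow} if its values are moderate and not negligible, and $f(u)/f(u')\approx1$ for all $u,u'\in D$. A \emph{slow embedding} of a countable field is an embedding in the ring of tame functions under which all nonzero elements are slow. Evaluation at any point of $D$ then induces the same valuation and the same residue map on the field.

\begin{lemma}\label{algebraic}
A slow embedding of $F$ extends to a slow embedding of $F^\alg$. Its values at the centre of $D$ can be prescribed by any embedding $F^\alg\to\sC$ which extends evaluation on $F$.
\end{lemma}

\begin{proof}
The minimal polynomial of an element $f\neq0$ has slow discriminant. So its roots are holomorphic on $D$. They are tame, since their graphs are the connected components of a definable set. The roots with the prescribed central values define an embedding, and $f$ and $1/f$ are moderate.

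Let $f_0$ be the central value. Write down the polynomial satisfied by $f/f_0$ and divide it by its largest coefficient. The standard part is a nonzero polynomial which does not depend on the point of $D$. So each value of $f/f_0$ is infinite or infinitely close to one of finitely many numbers. By connectedness, $f/f_0\approx1$.
\end{proof}

We will use two kinds of variables: $\nu\in\sC^l$, eventually restricted to integer values, and $m\in\sC^e$. A polydisc $\{|\nu|<r,\ |m|<\rho\}$ is \emph{large} if $\rho$ is infinite and $r>R^\varepsilon$ for some standard $\varepsilon>0$. By Cauchy's estimate, a holomorphic function with moderate values on a large polydisc has a Taylor series in $\K[[\nu,m]]$. This gives a homomorphism of differential rings, which is injective on any slowly embedded field.

\begin{lemma}\label{recentre}
Suppose we are given countably many tame functions with moderate values on a large polydisc $D$, whose series in $\K[[\nu,m]]$ are nonzero. Then they are all slow on a large polydisc inside $D$ centred at a point $(\nu_0,m_0)$ with $\nu_0\in{}^*\Z^l$. Its radii can be taken to be $\eta r$ and $\eta\rho$, for any sufficiently large infinitesimal $\eta$.
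\end{lemma}

\begin{proof}
We use a consequence of Cartwright's theorem \cite{Car35}, \cite[Chapter 2]{Hay94}: a holomorphic function on the unit disc which takes no value more than $p$ times satisfies $\max_{|u|\leq3/4}|f|\leq C_p\max_{|u|\leq1/2}|f|$.

Rescale $D$ to the unit polydisc. Let $f$ be one of the functions, and let $\kappa$ be its maximum modulus on the polydisc of radius $1/2$. Then $\kappa$ is moderate and not negligible. By o-minimality there is a standard $p$ such that the restriction of $f$ to each line through the origin is constant or at most $p$-valent. So $f/\kappa$ is finite on the polydisc of radius $3/4$, and its standard part is a nonzero holomorphic function.

Choose a standard point with real $\nu$-coordinates at which none of these countably many standard parts vanishes. The functions are slow on every infinitesimal polydisc infinitely close to this point. Since $r$ is infinite, we can centre one at a point which corresponds to an integral $\nu_0$.
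\end{proof}

Let $G$ be a complex abelian variety with period lattice $\Lambda$. A \emph{lattice polynomial} is a polynomial in $\nu$ of finite degree with coefficients in ${}^*\Lambda$. By Cauchy's estimate, a lattice polynomial which varies by $O(\log R)$ on a large polydisc is constant.

\begin{lemma}\label{weyl}
Let $\zeta(\nu)$ be a holomorphic map to ${}^*\fg$ with moderate values on a large polydisc. Then there are a positive $q\in{}^*\Z$ and a lattice polynomial $P$ such that $\zeta(q\nu)-P(\nu)\approx\zeta(0)$ on a large polydisc.
\end{lemma}

\begin{proof}
We use the following theorem of Schmidt \cite{Sch77}; see also \cite{May21}. Given $J$ and $J'$, there are $C,\kappa>0$ such that, for any $J'$ real polynomials of degree at most $J$ without constant term and any $x\geq2$, there is a positive integer $q<x$ at which all their values are within $Cx^{-\kappa}$ of $\Z$.

On $|\nu|\leq r^{1/2}$, the map $\zeta$ is infinitely close to a Taylor polynomial $\sum_{|\alpha|\leq J}\zeta_\alpha\nu^\alpha$ with $J$ standard. Choose $q<r^{1/4}$ such that every $q^{|\alpha|}\zeta_\alpha$ with $\alpha\neq0$ is within $O(r^{-\kappa/4})$ of some $\lambda_\alpha\in{}^*\Lambda$. Take $P=\sum_{\alpha\neq0}\lambda_\alpha\nu^\alpha$, and take a small power of $r$ as the new radius.
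\end{proof}

\section{Solving the equations}\label{sec:proof}

We now prove Theorem~\ref{main}, by induction on $n=\dim A$. The case $n=0$ is trivial, so let $n\geq1$.

If $\dim V>n$, a very general hyperplane section $V'$ is irreducible and is not contained in a given proper subvariety of $V$. For each of the countably many projections $\pi$ in the definitions of freeness and rotundity, $\dim\pi(V')=\min(\dim\pi(V),\dim V-1)$. So $V'$ is free and rotund, and we may assume that $\dim V=n$.

Let $k_0\subseteq\C$ be a countable algebraically closed field of definition for $A$ and $V$. It suffices to find an exponential point of ${}^*V$ which is generic over $k_0$. Indeed, $k_0$ may be taken to define any given proper subvariety, and transfer then gives a complex exponential point outside it.

Put $k=k_0(R)^\alg\subseteq\sC$, where $R$ will be chosen in Steps 4 and 5. Let $(z,w)$ be a generic point of $V$ over $k$, and write $z_B,w_B$ for its images modulo an abelian subvariety $B$.

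Call $B$ \emph{tight} if $\dim V/B=\dim A/B$. By submodularity and rotundity, the tight subvarieties are closed under sum and intersection. They include $0$ and $A$. Fix a maximal proper tight subvariety $S$, and a tight subvariety $S'$ which is minimal among those not contained in $S$.

\paragraph{Proof outline.} There are five steps.
\begin{enumerate}
\item We define partial solutions. In these the equations hold modulo some $B_0$, and the remaining equations are arranged in blocks.
\item If the first block of $z$ hardly varies in some quotient, we use the corresponding equations to define new functions.
\item Otherwise we solve the first block, using Theorem~\ref{degeneration} and Proposition~\ref{linear}.
\item When $S=0$, we deduce that there is a family of solutions along which $w$ varies.
\item We use such a family for $V/S$ to treat the general case.
\end{enumerate}

\paragraph{Step 1: Partial solutions.}

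Let $B_0\supseteq B_1\supseteq\cdots$ be abelian subvarieties, eventually zero and not necessarily distinct, and let $s\geq1$. We call the quotients $G_i=B_{i-1}/B_i$ \emph{blocks}, and put
\[F_i=k(w_{B_i},z_{B_{i+s}})^\alg\qquad(i\geq0).\]
So in the tower $F_0\subseteq F_1\subseteq\cdots$, the coordinate $z$ runs $s$ blocks ahead of $w$.

Let $L=(L_1,\dots,L_s):\C^e\to\fg_1\oplus\dots\oplus\fg_s$ be a linear map. Consider tuples $\bH=(H_i)_{i\geq1}$ of abelian subvarieties with $B_i\subseteq H_i\subseteq B_{i-1}$. Let $\rk(L/\bH)$ be the rank of the induced map to $\bigoplus_{i\leq s}\fb_{i-1}/\fh_i$, and put
\[\Delta(\bH)=\sum_{i\geq1}\Bigl(\dim B_{i-1}/H_i-\td(w_{H_i},z_{H_{i+s}}/F_{i-1})\Bigr)-\rk(L/\bH).\]
This is a supermodular function of $\bH$.

\begin{definition}
A \emph{partial solution} consists of $(B_i)$, $s$ and $L$ as above, moderate numbers $1=M_1\ll\dots\ll M_s$, and a slow embedding of $F_0$ over $k$ on a large polydisc with coordinates $\nu\in\sC^l$, $m\in\sC^e$, such that:
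\begin{enumerate}
\item[(P1)] $w_{B_0}=\exp x$, where $x=z_{B_0}-P(\nu)$ for a lattice polynomial $P$;
\item[(P2)] $M_i^{-1}\partial_mz_{B_i}\approx L_i$ for $1\leq i\leq s$;
\item[(P3)] $\td(F_0/k)=\dim A/B_0+e$;
\item[(P4)] $\Delta(\bH)\leq0$ for all $\bH$.
\end{enumerate}
It is \emph{admissible} if $S=0$, or else if $B_0\subseteq S\cap S'$, the image $x_{S'}$ is constant, and $x_S$ is a function of $\nu$ alone whose derivative is nowhere negligible.
\end{definition}

Condition (P4) is a graded form of rotundity. By (P3), the value of $\Delta$ at the smallest tuple $(B_i)_{i\geq1}$ is $e-\rk L$. So $L$ is injective, and this tuple maximises $\Delta$. With (P2), it follows that $\partial_mz_{B_s}$ has a non-negligible minor of size $e$. Note also that $x$ varies only infinitesimally, because $w_{B_0}$ does.

A second partial solution \emph{continues} the first if its $B_0$ is contained in the old one, its $F_0$ contains the old one, and its embedding extends the old embedding composed with a tame map
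\begin{equation}\label{eq:subst}
(\nu,m)\mapsto(\nu_0+q\nu,\ \mu(\nu,m)),\qquad\nu_0\in{}^*\Z^l,\quad 0<q\in{}^*\Z.
\end{equation}
The new $x$ then lifts the old one up to a constant period. In particular admissibility is preserved.

For a tight $B$, a \emph{family} for $V/B$ is a slow embedding of $k(z_B,w_B)^\alg$ over $k$, on a large polydisc with $e=0$, which satisfies (P1) with $B_0=B$. Its value at $\nu=0$ is an exponential point, generic over $k_0$. So our aim is to construct a family for $V$.

The initial chain is found by a minimisation, which resembles the choice of offsets for differential-algebraic equations in \cite{Pry01}.

\begin{lemma}\label{start}
Let $B\neq0$ be tight. A family for $V/B$ underlies a partial solution with $s=1$, $e=0$ and $B=B_0=B_1\neq B_2$.
\end{lemma}

\begin{proof}
Among chains $B=B_0=B_1\supseteq B_2\supseteq\cdots$ which are eventually zero, choose one which minimises
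\[\Phi=\sum_{i\geq0}\bigl(\td(w_{B_i},z_{B_{i+1}}/k)-\dim A/B_i\bigr).\]
The terms are nonnegative by rotundity, and they vanish when $B_i=B_{i+1}\in\{B,0\}$. So a minimiser exists, and by deleting terms we may assume that $B_2\neq B$. Given $\bH$, the chain $B,H_1,H_2,\dots$ is a competitor, and its value is $\Phi-\Delta(\bH)$. This gives (P4), and the other conditions are clear.
\end{proof}

Steps 2 and 3 begin with the same preparation. Let $B_1\subseteq H\subseteq B_0$, and let $L_H$ be $L_1$ modulo $\fh$. Apply Lemma~\ref{weyl} to $z_H(\nu,0)$. Then shrink $\rho$, keeping it infinite, so that $\rho\sup|\partial_mz_H-L_H|\approx0$. We obtain a lattice polynomial $P$ with
\begin{equation}\label{eq:prep}
x_H:=z_H-P(\nu)\approx x_H(0,0)+L_Hm.
\end{equation}
Modulo $\fb_0$, the new $P$ differs from the old one (after the substitution) by a lattice polynomial of infinitesimal variation, hence by a constant. So $\exp x_H$ lifts $w_{B_0}$.

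\paragraph{Step 2: Defining new functions.}

\begin{proposition}\label{expstep}
Suppose that an admissible partial solution has $L_H=0$ for some $H$ with $B_1\subseteq H\subsetneq B_0$. Then it has a continuation in which $B_0$ is replaced by $H$.
\end{proposition}

\begin{proof}
Apply (P4) with $H_1=H$ and $H_i=B_{i-1}$ for $i>1$. We see that $w_H$ is generic over $F_0$ in the fibre of $A/H\to A/B_0$ over $w_{B_0}$. By \eqref{eq:prep}, $y=\exp x_H$ is a tame map into this fibre, with infinitesimal variation. We claim that its series in $\K[[\nu,m]]$ is also generic in the fibre.

Let $Q\supseteq H$ be minimal such that the series of $x_H$ is constant modulo $\mathfrak q$, and put $Q'=Q+B_0$. Then $z_Q$ and $w_{Q'}$ are rational over $\K(\nu)$. The gradients of $\nu$ and of the elements of $F_0$ span a space of dimension $l+e$. So Fact~\ref{ax}, applied in $A/B_0$ and in $A/H$, gives
\begin{align}
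\td(F_0/\K(\nu))&\geq\dim Q'/B_0+e,\label{eq:ax1}\\
\td(F_0(y)/\K(\nu))&\geq\dim Q/H+e.\label{eq:ax2}
\end{align}
By (P3) and \eqref{eq:ax1}, $\td(z_Q,w_{Q'}/k)\leq\dim A/Q'$. Hence both $Q'$ and $Q$ are tight.

If $S=0$, then $Q'=A$ because $Q'\neq0$. So $z_Q$ is defined over $k$, and $Q=A$ by freeness. If $S\neq0$, admissibility gives $Q\subseteq S'$ and $Q\not\subseteq S$, so $Q=S'\supseteq B_0$. In both cases $Q=Q'$. Then \eqref{eq:ax2} gives
\[\td(F_0(y)/k)\geq\td(z_Q,w_Q/k)+\dim Q/H+e=\dim A/H+e,\]
which proves the claim.

Choose an affine chart of $A/H$ over $k_0$ containing $\st y$. By the claim, $w_H\mapsto y$ sends the nonzero elements of $F_0[w_H]$ to tame functions with moderate values and nonzero series. Lemmas~\ref{recentre} and~\ref{algebraic} give a slow embedding of $F_0(w_H)^\alg$. Conditions (P1)--(P3) hold, and the new $\Delta$ is the restriction of the old one to tuples with $H_1\subseteq H$.
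\end{proof}

\paragraph{Step 3: Solving a block.}

\begin{proposition}\label{linstep}
Suppose that in a partial solution the image of $L_1$ is not contained in the Lie algebra of a proper abelian subvariety of $G_1$. Then there is a continuation whose chain begins with $B_1$.
\end{proposition}

The hypothesis holds trivially when $G_1=0$.

\begin{proof}
\emph{The degeneration.} Let $I=\{s+1,2s+1,\dots\}$. Write
\[\Delta(\bH)=\Delta'(\bH)+\Delta''(\bH)-\td(w_{H_1},z_{H_{s+1}}/F_0),\]
where $\Delta''$ is the sum of the terms of $\Delta$ with index in $I$. Then $\Delta''$ depends only on the $H_i$ with $i\in I$, and $\Delta'$ only on the others. Let $c(H_{s+1})$ be the maximum of $\Delta''$ for given $H_{s+1}$, and let $c_1(H_1)$ be the maximum of $\Delta'$ for given $H_1$. These functions are supermodular, and (P4) gives $c(B_s)=c_1(B_0)=0$. Shrinking $H_{s+1}$ does not decrease $\Delta''$, so $c$ is order-reversing.

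Choose $F_0$-points $z^0$ of $\fa/\fb_{s+1}$ and $w^0$ of $A/B_1$ which lift $z_{B_s}$ and $w_{B_0}$. Let $Z\subseteq\fg_{s+1}\times G_1$ be the locus over $F_0$ of
\[(z_{B_{s+1}}-z^0,\ y),\qquad y=w_{B_1}-w^0.\]
By (P4), $Z$ satisfies \eqref{eq:demand}, with $\mathcal L$ the set of Lie algebras of abelian subvarieties of $G_{s+1}$. Apply Theorem~\ref{degeneration} over the valued field $F_0$, taking $\gamma_0$ to be a power of $R$ infinitely larger than $M_s$ and $|z^0|$. We obtain a flag
\[B_s=C_0\supsetneq C_1\supsetneq\dots\supsetneq C_u=B_{s+1},\]
weights $M'_1\ll\dots\ll M'_u$ in $F_0$ for its successive quotients, and a component $X$ of the initial variety. If $G_{s+1}=0$, we take instead $u=1$ and a single trivial quotient.

The variety $X\subseteq\gr\fg_{s+1}\times G_1$ is defined over the residue field of $F_0$, a countable subfield of $\C$. For $C_j\subseteq N_j\subseteq C_{j-1}$ and $B_1\subseteq H_1\subseteq B_0$ it satisfies
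\begin{equation}\label{eq:X}
\dim\pi_{N,H_1}X\geq c_1(H_1)+\sum_j\bigl(c(N_j)-c(C_{j-1})\bigr).
\end{equation}

\emph{The new linear map.} Let $k_1\subseteq\C$ be a countable algebraically closed field containing the residue field of $F_0$ and the entries of $L$. Let $p\in X(\C)$ be generic over $k_1$, and let $\alpha,\beta$ be the projections of $T_pX$ to $\gr\fg_{s+1}$ and $\fg_1$. Define
\[\Theta:\C^e\oplus T_pX\to\fg_1,\qquad\Theta(m,v)=L_1m-\beta v,\]
and let $L'$ be the restriction to $\ker\Theta$ of $(m,v)\mapsto(L_2m,\dots,L_sm,\alpha v)$.

Fix $H_2,\dots,H_s$ and $N=(N_j)$. Let $\mathcal W$ be the space of pairs $(m,v)$ for which $L_im$ vanishes modulo $H_i$ for $2\leq i\leq s$ and $\alpha v$ vanishes modulo $N$. It is a direct sum $\mathcal W_1\oplus\mathcal W_2$ with $\mathcal W_1\subseteq\C^e$ and $\mathcal W_2\subseteq T_pX$. The space $\beta\mathcal W_2$ is the tangent space at a generic point of the image in $G_1$ of the fibre of $X$ through $p$ modulo $N$. Apply Lemma~\ref{tangent} to this image and to $L_1\mathcal W_1$. We get $H_1$ such that the space
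\[\mathcal W'=\{(m,v)\in\mathcal W:L_1m,\ \beta v\in\fh_1/\fb_1\}\]
contains $\mathcal W\cap\ker\Theta$ and is mapped by $\Theta$ onto $\fh_1/\fb_1$. Hence
\begin{equation}\label{eq:codim}
\operatorname{codim}(\mathcal W\cap\ker\Theta)=\dim H_1/B_1+\rk(L/\bH)+\dim\pi_{N,H_1}X.
\end{equation}

First take $H_2,\dots,H_s$ and $N$ as large as possible, so that $\mathcal W$ is the whole space. In this case $c_1(H_1)\geq\dim B_0/H_1-\rk(L/\bH)$. So \eqref{eq:X} and \eqref{eq:codim} show that $\Theta$ is surjective. In general, \eqref{eq:codim} now says that for the $H_1$ chosen above,
\begin{equation}\label{eq:rank}
\rk\bigl(L'/(H_2,\dots,H_s,N)\bigr)=\rk(L/\bH)+\dim\pi_{N,H_1}X-\dim B_0/H_1.
\end{equation}

\emph{The new chain.} For $0\leq j<u$, let $\mathbf C^j=(C^j_i)_{i\in I}$ be the largest maximiser of $\Delta''$ subject to $C^j_{s+1}=C_j$. Then $\mathbf C^0=(B_{i-1})_{i\in I}$. Put $\mathbf C^u=(B_i)_{i\in I}$, which also maximises $\Delta''$, since the smallest tuple maximises $\Delta$. By supermodularity, $\mathbf C^0\supseteq\dots\supseteq\mathbf C^u$.

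Delete the first block, and divide each block $G_i$ with $i\in I$ into the $u$ blocks $C^{j-1}_i/C^j_i$. Replace $s$ by $s-1+u$ and $L$ by $L'$. The new tower of fields begins with $F_1$, and is obtained by inserting the fields $k(w_{C^j_i},z_{C^j_{i+s}})^\alg$ in the old one.

A tuple for the new chain consists of the $H_i$ with $1<i\notin I$, together with tuples $\mathbf N^j$ between $\mathbf C^j$ and $\mathbf C^{j-1}$. Let $N_j$ be the first entry of $\mathbf N^j$. The terms which involve $\mathbf N^j$ contribute
\[\Delta''(\mathbf N^j)-\Delta''(\mathbf C^{j-1})\leq c(N_j)-c(C_{j-1}).\]
Choose $H_1$ as in \eqref{eq:rank}. Then the value of the new $\Delta$ is at most
\[\Delta'(\bH)+\sum_j\bigl(c(N_j)-c(C_{j-1})\bigr)-\dim\pi_{N,H_1}X,\]
which is at most $0$ by \eqref{eq:X}. This is (P4). Since $\dim\ker\Theta=e+\dim Z-\dim G_1$, condition (P3) also holds.

\emph{An approximate solution.} So far $p$ was any generic point, and we now choose it. Make the preparation \eqref{eq:prep} with $H=B_1$. This does not alter the valuation on $F_0$. Let $x^0$ be a holomorphic logarithm of $w^0$ which agrees with $x_{B_1}$ modulo $\fb_0$. Then $\zeta=x_{B_1}-x^0$ takes values in ${}^*\fg_1$, and
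\[\zeta\approx\zeta(0,0)+L_1m.\]
The equation to be solved is $y=\exp\zeta$.

Let $Y$ be the closure of the image of $X$ in $G_1$, and let $\tau=\st\exp\zeta(0,0)$. As $\Theta$ is surjective, Proposition~\ref{linear} applies to $Y$ and the image of $L_1$. It gives a point $y_0\in Y$, generic over $k_1$, in the closure of $\tau+\exp L_1(\C^e)$. Take $p$ generic in $X$ and lying over $y_0$. By saturation there is $m_0$ with $|m_0|<\rho/2$ and $\exp\zeta(0,m_0)\approx y_0$. Move the origin of $m$ to $m_0$ and halve $\rho$. Then $\exp\zeta(\nu,0)\approx y_0$ for all $\nu$.

\emph{The exact solution.} Let $\sigma$ be the generic point of $Z$ with its additive coordinates divided by their weights. Embed $F_0$ in $\sC$ by evaluation at the origin. By Lemma~\ref{initial}, $p$ is the standard part of a rescaled point of $Z(\sC)$. This point is generic over $F_0$, because $\dim X=\dim Z$. So the embedding extends to $F_1$, with $\st\sigma=p$.

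Choose rational functions over $k_0$ which are regular at $p$ and give local coordinates on $X$ there. Let $t=(t_1,\dots,t_d)$ be their values at $\sigma$, and let $t^0\in\sC^d$ be the image of $t$. Then $\st t^0$ is algebraically independent over the residue field of $F_0$. So if we treat $t$ as a new variable ranging over an infinitesimal polydisc about $t^0$, every nonzero polynomial in $F_0[t]$ is slow. By Lemma~\ref{algebraic} we get a slow embedding of $F_1$ in functions of $(\nu,m,t)$, with $\sigma\approx p$.

This holds for every infinitesimal radius. By overspill, $\sigma$ extends holomorphically to a polydisc of standard radius in $t$, with values in a small neighbourhood of $p$. Its standard part is the local parametrisation of $X$ by $t$. By Cauchy's estimate, for $m\approx0$ and $t\approx t^0$ we have $\partial_m\sigma\approx0$, and $\partial_t\sigma$ is infinitely close to the corresponding isomorphism $\C^d\to T_pX$. We identify these two spaces and replace $t$ by $t-t^0$.

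Let $\psi(\nu,m,t)$ be the infinitesimal logarithm of $\exp\zeta-y$, for $(m,t)\approx0$. Then $\partial_{(m,t)}\psi\approx\Theta$. Fix a complement of $\ker\Theta$, and an infinitesimal $\eta$ infinitely larger than $\sup_\nu|\psi(\nu,0,0)|$. Take any $\nu$ and any $v\in{}^*\!\ker\Theta$ with $|v|<\eta$. By the contraction principle, there is a unique $v'$ in the complement with $|v'|\leq\eta$ and $\psi(\nu,v+v')=0$. It is a tame function of $(\nu,v)$, and $\partial_vv'\approx0$. Restricting the embedding of $F_1$ to this graph gives (P1) for $B_1$.

Finally, evaluate the $M'_j$ at the origin, and let $M$ be the first entry of the list
\[M_2\ll\dots\ll M_s\ll M'_1\ll\dots\ll M'_u.\]
It is infinite. Take $\eta\geq1/\log R$ so large that $\eta M$ is infinite, and use $Mv$ as the new variable $m$. The new radius is $\eta|M|$. Divide the list by $M$ to obtain the new scales. Condition (P2) holds for the blocks $G_2,\dots,G_s$ by the old (P2). It holds for the blocks $C_{j-1}/C_j$ by our estimates for the derivatives of $\sigma$, since $z^0$ and the $M'_j$ have slow or zero coordinates and $|z^0|\ll M'_1$.
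\end{proof}

One of Propositions~\ref{expstep} and~\ref{linstep} applies to any admissible partial solution with $B_0\neq0$. Each application either lowers $\dim B_0$, or leaves it unchanged and lowers the index of the first nontrivial block. Therefore
\begin{equation}\label{eq:run}
\text{every admissible partial solution can be continued to a family for $V$.}
\end{equation}

\paragraph{Step 4: Varieties without tight quotients.}

Suppose that $S=0$. Then Lemma~\ref{start} with $B=A$, followed by \eqref{eq:run}, already proves the theorem. For the general case we need a little more.

\begin{proposition}\label{moving}
If $S=0$, then for a suitable $R$ there is a family for $V$ in which $\partial_\nu x$ is nowhere negligible.
\end{proposition}

\begin{proof}
Suppose first that $V=(z_0+L)\times Y$ with $L$ linear. The image of the period lattice $\Lambda$ in $\fa/L$ is not discrete. Otherwise $L$ would be the Lie algebra of an abelian subvariety, so freeness would give $L=\fa$, and then $Y$ would be a point, contrary to freeness. The rank of this image therefore exceeds $\dim_\R\fa/L$. By the pigeonhole principle and transfer, there is $\lambda\in{}^*\Lambda$ whose distance from $L$ is a nonzero infinitesimal, which we take to be $1/R$, and such that $\lambda$ is moderate.

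Let $\lambda'$ be the nearest point of ${}^*L$, and let $v\in L$ be generic over $k_0$. For large standard $j$, the formula
\[z=z_0+R^jv+\nu\lambda'+m,\qquad|\nu|<R^{1/2},\quad m\in{}^*L,\quad|m|<\log R,\]
defines a slow embedding of $k(z)$. By Lemma~\ref{algebraic} we get a partial solution with $B_0=A$, $B_1=0$ and $s=1$, for which (P4) is rotundity. Continue it to a family. By \eqref{eq:subst}, $z-q\nu\lambda$ varies by $O(\log R)$ along the family. So $P-q\nu\lambda$ is constant. Thus $\partial_\nu x\equiv-q\lambda$ modulo $L$, and $|\partial_\nu x|\geq1/R$.

Now suppose that $V$ is not of this form, and take any $R$. Start from Lemma~\ref{start} with $B=A$ and no variable $\nu$. Removing the trivial first block by Proposition~\ref{linstep} gives a partial solution $\mathcal S_1$ with $B_0=A\neq B_1$. One more application of Step 2 or Step 3 gives $\mathcal S_2$, with $B_0\neq A$.

Both can be taken to have radius $\rho=R^\varepsilon$ for a standard $\varepsilon>0$. Indeed, the field $F_0$ of $\mathcal S_1$ has the same value group $R^\Q$ as $k$. So the number $M$ in Step 3 is comparable to a positive power of $R$. This field is also closed under $\partial_m$. So in Step 2 the infinitesimal $\partial_mz_H$ is bounded by a negative power of $R$.

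Let $\mathcal S$ be $\mathcal S_2$ if its $B_0$ is nonzero, and $\mathcal S_1$ otherwise. From now on $B_i$, $F_0$ and $e$ refer to $\mathcal S$. Substitute $\nu+m$ for $m$, where $\nu\in\sC^e$, $|\nu|<\rho^{1/3}$ and $|m|<\log R$. This is again a partial solution, with constant $P$, and we continue it to a family. Along the family, the original parameter of $\mathcal S$ is
\begin{equation}\label{eq:param}
\nu_0+q\nu+O(\log R).
\end{equation}
By Cauchy's estimate its derivative at $0$ is infinitely close to $q$ times the identity. So the gradients of the elements of $F_0$ in $\K[[\nu]]$ span a space of dimension $e$.

Suppose that $x$ is constant in $\K[[\nu]]$. Then so are $w$ and $z_{B_0}$, the latter because $P$ is constant modulo $\fb_0$. By (P3), $B_0$ is tight. So $B_0=A$ and $\mathcal S=\mathcal S_1$, and by the choice of $\mathcal S$ we have $B_1=0$. Thus $F_0=k(z)^\alg$, and $e$ is the dimension of the projection $W$ of $V$ to $\fa$.

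In $\mathcal S_1$ the derivative $\partial_mz$ is finite. By Cauchy's estimate, $z$ is infinitely close to an affine function on $|m|\leq2\rho^{1/3}$. By \eqref{eq:param}, $P$ is within $O(\log R)$ of an affine function of $\nu$, so its coefficients of degree above $1$ vanish. Hence $z=P+x$ is affine of rank $e$ in $\K[[\nu]]$, while $w$ is constant. It follows that the closure of $W$ is an affine subspace, and is the generic fibre of $V\to A$. So $V$ has the excluded form, a contradiction.

Thus some coordinate of $\partial_\nu x$ has nonzero series, and Lemma~\ref{recentre} makes it slow.
\end{proof}

\paragraph{Step 5: The general case.}

Suppose that $S\neq0$. By maximality $S+S'=A$, and $B=S\cap S'$ is tight. We have isogenies
\[S'/B\times S/B\longrightarrow A/B\longrightarrow A/S\times A/S',\]
whose composite is a product of two isogenies. Comparing dimensions, $V/B$ maps onto $V/S\times V/S'$. So a component of the preimage of $V/B$ under the first isogeny is a product $V_1\times V_2$, where $V_1$ and $V_2$ are components of the preimages of $V/S$ and $V/S'$. Both are free and rotund, and are defined over $k_0$.

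The variety $V_1$ has no tight subvarieties other than the trivial two. So Proposition~\ref{moving} gives a number $R$ and a family for $V_1$ with nowhere negligible $\partial_\nu x$. Let $F$ be its field. Since $S'\neq0$, the exponential points of $V_2$ are Zariski dense by induction on $n$.

Let $U$ be a dense affine open subset of $V_2$ over $k_0$. Write a nonzero element of $F\otimes k_0[U]$ as $h=\sum f_ig_i$, with the $g_i$ linearly independent over $k_0$ and $f_1$ the largest of the $f_i$. Then $\bar h=\sum\st(f_i/f_1)g_i$ is a nonzero function on $U$. At any complex point $p$ with $\bar h(p)\neq0$, we have
\[R^{-1}<\left|\frac{h(0,p)}{f_1(0)}\right|<R,\qquad\sup_\nu\left|\frac{h(\nu,p)}{h(0,p)}-1\right|<\frac1j\quad(j=1,2,\dots).\]
By density, any finitely many of these conditions hold at some exponential point. By saturation, some exponential point $p$ of ${}^*U$ satisfies them for all $h$ and $j$.

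Evaluation at $p$ is then a slow embedding of $k(V_1\times V_2)$. By Lemma~\ref{algebraic} and the first isogeny, we obtain a family for $V/B$ in which $x_{S'}$ is constant and $\partial_\nu x_S$ is nowhere negligible. If $B=0$ we are done. Otherwise Lemma~\ref{start} gives an admissible partial solution, and \eqref{eq:run} gives a family for $V$. This completes the proof of Theorem~\ref{main}. \qed

\section{Final remarks}\label{sec:final}

The proof uses no Diophantine property of the periods or of the coefficients of $V$. Lemma~\ref{weyl} is uniform in the coefficients, and the one place where good rational approximations could interfere is dealt with by the choice of $R$ in Proposition~\ref{moving}. The argument gives no bound for the smallest solution. It also does not give complex solutions which are generic over a prescribed finitely generated field, as the strong form of the conjecture requires.

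Compactness of $A$ is essential in Step 3, where we take the standard part of $\exp\zeta(0,0)$ and apply Proposition~\ref{linear}. For $\gm^n$ the real part of $\zeta$ may be infinite, and solutions can occur only where it lies close to the tropicalisation of the relevant fibre. To extend the method to algebraic tori, one would need a version of Theorem~\ref{degeneration} which also preserves these real conditions, together with a way to satisfy them along the solutions of the earlier blocks.

\begin{thebibliography}{AKM23}

\bibitem[AKM23]{AKM23} V. Aslanyan, J. Kirby and V. Mantova. A geometric approach to some systems of exponential equations. \emph{Int. Math. Res. Not.}, 2023. arXiv:2105.12679.

\bibitem[Asl26]{Asl26} V. Aslanyan. Modular Existential Closedness. arXiv:2610.35409, 2026.

\bibitem[Ax72]{Ax72} J. Ax. Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups. \emph{Amer. J. Math.} 94, 1972.

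\bibitem[BK18]{BK18} M. Bays and J. Kirby. Pseudo-exponential maps, variants, and quasiminimality. \emph{Algebra Number Theory} 12, 2018.

\bibitem[BM17]{BM17} W. D. Brownawell and D. Masser. Zero estimates with moving targets. \emph{J. Lond. Math. Soc.} 95, 2017.

\bibitem[Car35]{Car35} M. L. Cartwright. Some inequalities in the theory of functions. \emph{Math. Ann.} 111, 1935.

\bibitem[DD88]{DD88} J. Denef and L. van den Dries. $p$-adic and real subanalytic sets. \emph{Ann. of Math.} 128, 1988.

\bibitem[Gal23]{Gal23} F. Gallinaro. Exponential sums equations and tropical geometry. \emph{Selecta Math.} 29, 2023.

\bibitem[Gal24]{Gal24} F. Gallinaro. On some systems of equations in abelian varieties. \emph{Int. Math. Res. Not.}, 2024. arXiv:2206.14074.

\bibitem[Hay94]{Hay94} W. K. Hayman. \emph{Multivalent Functions}. Second edition, Cambridge University Press, 1994.

\bibitem[Kir09]{Kir09} J. Kirby. The theory of the exponential differential equations of semiabelian varieties. \emph{Selecta Math.} 15, 2009.

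\bibitem[Kir19]{Kir19} J. Kirby. Blurred complex exponentiation. \emph{Selecta Math.} 25, 2019.

\bibitem[KSZ92]{KSZ92} M. Kapranov, B. Sturmfels and A. Zelevinsky. Chow polytopes and general resultants. \emph{Duke Math. J.} 67, 1992.

\bibitem[Lan75]{Lan75} S. G. Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101, 1975.

\bibitem[May21]{May21} J. Maynard. Simultaneous small fractional parts of polynomials. \emph{Geom. Funct. Anal.} 31, 2021.

\bibitem[MM24]{MM24} V. Mantova and D. Masser. Polynomial-exponential equations -- some new cases of solvability. \emph{Proc. Lond. Math. Soc.}, 2024. arXiv:2303.05592.

\bibitem[MS15]{MS15} D. Maclagan and B. Sturmfels. \emph{Introduction to Tropical Geometry}. American Mathematical Society, 2015.

\bibitem[Pry01]{Pry01} J. D. Pryce. A simple structural analysis method for DAEs. \emph{BIT} 41, 2001.

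\bibitem[Rob73]{Rob73} A. Robinson. Function theory on some nonarchimedean fields. \emph{Amer. Math. Monthly} 80, 1973.

\bibitem[Sch77]{Sch77} W. M. Schmidt. \emph{Small Fractional Parts of Polynomials}. CBMS Regional Conference Series 32, American Mathematical Society, 1977.

\bibitem[Zil05]{Zil05} B. Zilber. Pseudo-exponentiation on algebraically closed fields of characteristic zero. \emph{Ann. Pure Appl. Logic} 132, 2005.

\end{thebibliography}

\end{document}
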